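\documentclass[12pt]{article}

\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\supp{\mathop{\rm supp}}
\newcommand\Per{\mathop{\rm Per}}
\newcommand\bbt{\mathbb{T}}
\newcommand\bbr{\mathbb{R}}
\newcommand\bbz{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\nph{\varphi}
\newcommand\ccm{{\mathcal{M}}}
\newcommand\ccn{{\mathcal{N}}}
\newcommand\ccc{{\mathcal{C}}}
\newcommand\cck{{\mathcal{K}}}
\newcommand\ccu{{\mathcal{U}}}
\newcommand\pf{\noindent\textit{Proof. }}
\newcommand\eop{$\diamondsuit$\hfill\bigskip}

\begin{document}

\title{Sets of uniqueness and masa-bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction and preliminaries}

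Since the work of Arveson \cite{a} and Froelich \cite{f}, exceptional sets of
Fourier analysis have been studied together with bimodules over maximal
abelian selfadjoint algebras (masas). In \cite{t} Todorov proved that
bimodules of finite width are synthetic, built a non-synthetic thin bimodule
from a subset of the circle, and gave a criterion for the synthesis of a
union. Here we take up the question of unions for sets of uniqueness, which
correspond to bimodules without non-zero compact operators. We solve two
classical problems that go back to Bary, the interior problem and the union
problem. Our main result is that every set of multiplicity for trigonometric
series contains a closed set of multiplicity. We then prove that a countable
union of Borel sets of uniqueness is a set of uniqueness, both for
trigonometric series and for masa-bimodules. We begin with the terminology and
the facts that will be used.

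Let $\bbt=\bbr/2\pi\bbz$ and $e_n(t)=e^{int}$. The partial sums of a
trigonometric series $S=\sum_{n\in\bbz}c_ne_n$ are
$$s_N(S,x)=\sum_{|n|\leq N}c_ne^{inx}.$$
A subset $E\subseteq\bbt$ is a \textbf{set of uniqueness} if the zero series
is the only one with $s_N(S,x)\to0$ for all $x\notin E$. Otherwise $E$ is a
\textbf{set of multiplicity}. Subsets of sets of uniqueness are clearly sets
of uniqueness.

We write $A(\bbt)$ for the algebra of absolutely convergent Fourier series,
with the $\ell^1$ norm of the coefficients. A \textbf{pseudofunction} is a
distribution $S=\sum c_ne_n$ with $c_n\to0$. With the norm $\|S\|=\sup|c_n|$
the pseudofunctions form a Banach $A(\bbt)$-module $PF$, whose dual is
$A(\bbt)$. The following results of Cantor, Lebesgue, Riemann and Rajchman can
be found in Chapter IX of \cite{z} and in \cite{kl}.

\begin{theorem}\label{th_classical}
(i) A trigonometric series which converges on a set of positive measure is a
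pseudofunction.

(ii) If $S\in PF$ and $\nph\in C^\infty(\bbt)$, then
$s_N(\nph S,x)-\nph(x)s_N(S,x)\to0$ for every $x$.

(iii) A closed set is a set of multiplicity if and only if it contains the
support of a non-zero pseudofunction.
\end{theorem}

Bary \cite{b} proved that a countable union of closed sets of uniqueness is a
set of uniqueness. The \textbf{union problem} asks whether the same holds for
Borel sets, or at least for two of them. The \textbf{interior problem} asks
whether a Borel set is a set of uniqueness whenever all its closed subsets
are. Both are recorded as open, already for $G_\delta$ sets, by Kechris and
Louveau \cite{kl}, and we know of no later solution. Kholshchevnikova treated
unions of two disjoint $G_\delta$ sets, and Carlet and Debs treated sequences
of sets which are relatively closed in their union (see \cite{kl}). Debs and
Saint Raymond \cite{dsr} and Kechris and Louveau \cite{kl} showed that a
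closed set of multiplicity still contains such a set after countably many
closed sets of uniqueness have been removed from it. It is also proved in
\cite{dsr} that Borel sets of uniqueness are meagre.

To treat pseudofunctions and operators together, we use supports in Banach
modules. Let $A$ be a unital regular semisimple commutative Banach algebra
whose spectrum $\Omega$ is a compact metric space, and let $\ccn$ be a unital
Banach $A$-module. The \textbf{support} of $v\in\ccn$ is the set $\supp v$ of
common zeros of the ideal $\{f\in A:fv=0\}$. Regularity has the following
standard consequences. If $f$ vanishes near $\supp v$, then $fv=0$. We have
$\supp fv\subseteq\supp f\cap\supp v$, and the elements supported in a given
closed set form a closed submodule. By a partition of unity, $v$ is a finite
sum of multiples $f_iv$ whose supports have arbitrarily small diameter.
Finally, $\ccn^*$ is a module under $(f\lambda)(v)=\lambda(fv)$, and
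$\lambda(v)\neq0$ implies $\supp\lambda\cap\supp v\neq\emptyset$. For
$\ccn=PF$ we recover the support of a distribution.

Now let $X$ and $Y$ be compact metric spaces with finite Borel measures $\mu$
and $\nu$, and let $\cck$ be the space of compact operators from $L^2(X,\mu)$
to $L^2(Y,\nu)$. By a \textbf{masa-bimodule} we mean a space of operators
between these Hilbert spaces which is a bimodule over the two multiplication
masas. The projective tensor product $V=C(X)\hat\otimes C(Y)$ is a regular
semisimple algebra with spectrum $X\times Y$ \cite{v}. It acts contractively
on $\cck$ by $(a\otimes b)\cdot T=M_bTM_a$, where $M_a$ and $M_b$ are
multiplication operators. The support of $T$ is the complement of the union of
all open rectangles $\alpha\times\beta$ with $P(\beta)TP(\alpha)=0$, where
$P(\alpha)$ is multiplication by the characteristic function of $\alpha$. This
is the support in the sense of \cite{a}.

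\begin{definition}\label{d_op}
A subset $\kappa\subseteq X\times Y$ is an \textbf{operator set of uniqueness}
if it does not contain the support of a non-zero compact operator.
\end{definition}

For closed sets this is the notion studied by Shulman, Todorov and Turowska
\cite{stt}. In the notation of \cite{t} it then says that
$\ccm_{max}(\kappa)\cap\cck=\{0\}$.

\smallskip

Section \ref{s_main} solves the interior problem, with no measurability
assumption on the set. In Section \ref{s_unions} we prove an approximation
theorem for Banach modules by means of an infinite game. From it we obtain the
solution of the union problem (Theorem \ref{th_union}) and its counterpart for
masa-bimodules (Theorem \ref{th_op}). We end by showing that uniqueness of an
arbitrary subset of the circle is detected by compact operators.

\section{The main result}\label{s_main}

\begin{theorem}\label{th_main}
Every set of multiplicity contains a closed set of multiplicity.

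More precisely, let $S$ be a trigonometric series which converges to zero
almost everywhere. Then $S$ is a limit, in the norm of $PF$, of
pseudofunctions whose supports are contained in
$$D=\{x\in\bbt:\sup_N|s_N(S,x)|=\infty\}.$$
\end{theorem}

We need four lemmas. The difficulty is that the sums $s_N(S,x)$ see only the
part of $S$ which is even about $x$, so their boundedness says only that $S$
is approximately odd about $x$. Oddness about two points, however, gives
periodicity. This lets us wind a small piece of $S$ round a circle, where the
odd part can be handled by averaging over frequencies.

Throughout, $C$ denotes an absolute constant which may change from line to
line. For a function $g$ on $\bbt$ or $\bbr$ we put $R_yg(t)=g(2y-t)$.

\begin{lemma}\label{l_circle}
Let $0<c<1$, $\eps>0$ and $\sigma\in PF$, and let $E\subseteq\bbt$ contain
$0$. Suppose that
$$|\langle\sigma,u+R_yu\rangle|\leq\eps\|u\|\qquad(y\in E,\ u\in A(\bbt)).$$
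Then there is a convex combination $\chi$ of characters $e_n$, each satisfying
$|1-e_n|<c$ on $E$, such that $\|\chi\sigma\|\leq10\eps/c$.
\end{lemma}

\pf Put $a_n=\langle\sigma,e_n\rangle$. By hypothesis,
$|a_n+e^{2iny}a_{-n}|\leq\eps$ for $y\in E$. In particular
$|a_n+a_{-n}|\leq\eps$. Since $a_n\to0$, the set
$$G=\{y\in\bbt:\sup_n|a_n+e^{2iny}a_{-n}|<2\eps\}$$
is an open neighbourhood of $E$. Define
$$d(n)=\sup_{y\in G}|1-e^{iny}|,\qquad n\in\bbz.$$
This function is even and subadditive, and $|a_{\pm n}|\,d(2n)\leq3\eps$.
Hence the odd sequence $b_n=(a_n-a_{-n})/2$ satisfies
\begin{equation}\label{e_b}
|a_n-b_n|\leq\eps/2,\qquad |b_n|\,d(2n)\leq3\eps .
\end{equation}
Since $G$ contains an arc, $d(n)=2$ when $|n|$ is large. We may therefore put
$$w(n)=\max\{c-d(n),0\},\qquad W=\sum_nw(n),\qquad
\chi=\frac1W\sum_nw(n)e_n ,$$
where the sums are finite and $W\geq w(0)=c$. The characters which occur in
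$\chi$ satisfy $|1-e_n|<c$ on $E$.

Fix $k\in\bbz$. We have
$\langle\chi\sigma,e_k\rangle=W^{-1}\sum_nw(n-k)a_n$. By (\ref{e_b}) and the
oddness of $b$,
$$|\langle\chi\sigma,e_k\rangle|\leq\frac\eps2+
\frac1{2W}\sum_n|w(n-k)-w(-n-k)|\,|b_n| .$$
We split the last sum into two parts. If $d(2n)>c/2$, then
$|b_n|\leq6\eps/c$, so these terms contribute at most $12\eps W/c$. If
$d(2n)\leq c/2$, then $w(2n)\geq c/2$, so there are at most $2W/c$ such
indices $n$. By subadditivity,
$$|w(n-k)-w(-n-k)|\leq d(2n),$$
so each of these terms is at most $3\eps$. Together they contribute at most
$6\eps W/c$. Thus
$|\langle\chi\sigma,e_k\rangle|\leq\eps/2+9\eps/c\leq10\eps/c$. \eop

In order to change scale we pass to the line. Let $A(\bbr)$ be the algebra of
functions $g(t)=\int\hat g(\xi)e^{i\xi t}d\xi$ with
$\|g\|=\int|\hat g|<\infty$, and let $A_c$ consist of its compactly supported
elements. For a compactly supported distribution $T$ we put
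$\|T\|=\sup_\xi|\langle T,e^{i\xi t}\rangle|$; this is the norm dual to that
of $A(\bbr)$. Both norms are preserved by affine changes of variable, acting
on distributions by duality. Multiplication by $u\in A(\bbt)$, regarded as a
periodic function, increases either norm by a factor of at most $\|u\|$.

We call a distribution $S$ on $\bbr$ a \textbf{local pseudofunction} if
$\langle\nph S,e^{i\xi t}\rangle\to0$ as $|\xi|\to\infty$, for every
$\nph\in C_c^\infty(\bbr)$. Then $\langle S,g\rangle$ and $gS$ are defined for
$g\in A_c$, and the Fourier transform of $gS$ also tends to zero. An element
of $PF$, regarded as a periodic distribution, is a local pseudofunction.

For $g\in A_c$ let $\Per g(t)=\sum_kg(t+2\pi k)$. Then
\begin{equation}\label{e_per}
\|\Per g\|_{A(\bbt)}\leq C\|g\|\qquad\mbox{if }\supp g\subseteq[-8\pi,8\pi].
\end{equation}
Indeed, if $\psi\in C_c^\infty(\bbr)$ equals $1$ on this interval, then
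$g=\int\hat g(\xi)\psi e^{i\xi t}d\xi$. The Fourier coefficients of
$\Per(\psi e^{i\xi t})$ are $\hat\psi(n-\xi)$, and
$\sum_n|\hat\psi(n-\xi)|$ is bounded in $\xi$.

\begin{lemma}\label{l_local}
Let $S$ be a local pseudofunction, let $\eps>0$, and let
$E\subseteq[-3\pi,3\pi]$ be a closed set containing $0$ and $\pi$. Suppose
that
$$|\langle S,g+R_yg\rangle|\leq\eps\|g\|$$
for all $y\in E$ and all $g\in A_c$ supported in $[-10\pi,10\pi]$. If
$f\in A_c$ is supported in $[-3\pi,3\pi]$ and $\supp fS\subseteq E$, then
$\|fS\|\leq C\eps\|f\|$.
\end{lemma}

\pf Let $\tau=R_\pi R_0$, so that $\tau g(t)=g(t-2\pi)$. Since
$$\tau g-g=(R_0g+R_\pi R_0g)-(g+R_0g),$$
we have
\begin{equation}\label{e_shift}
|\langle S,\tau g-g\rangle|\leq2\eps\|g\|\qquad
\mbox{if }\supp g\subseteq[-10\pi,10\pi].
\end{equation}
Fix $\nph\in C_c^\infty(-2\pi,2\pi)$ with $\Per\nph=1$, and define
$\sigma\in PF$ by
$$\langle\sigma,u\rangle=\langle S,\nph u\rangle,\qquad u\in A(\bbt).$$
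If $g\in A_c$ is supported in $[-8\pi,8\pi]$ and $g_k=\nph\,\tau^{-k}g$, then
$$g=\sum_{|k|\leq4}\tau^kg_k,\qquad \nph\Per g=\sum_{|k|\leq4}g_k .$$
The functions $\tau^jg_k$ with $|j|\leq4$ are supported in $[-10\pi,10\pi]$.
Repeated use of (\ref{e_shift}) therefore gives
\begin{equation}\label{e_wind}
|\langle S,g\rangle-\langle\sigma,\Per g\rangle|\leq C\eps\|g\|\qquad
\mbox{if }\supp g\subseteq[-8\pi,8\pi].
\end{equation}
Let $u\in A(\bbt)$ and $y\in E$. The function $\nph u+R_y(\nph u)$ is
supported in $[-8\pi,8\pi]$ and its periodization is $u+R_yu$. By
(\ref{e_wind}) and the hypothesis,
$$|\langle\sigma,u+R_yu\rangle|\leq C\eps\|u\|.$$

Points are sets of spectral synthesis \cite{katz}, so there is $v\in A(\bbt)$
with $\|v\|\leq1/2$ which equals $1-e_1$ near $0$. Fix an absolute constant
$c\in(0,1)$ such that $v(s)=1-e^{is}$ whenever $|1-e^{is}|<c$. Lemma
\ref{l_circle}, applied to the image of $E$ in $\bbt$, gives a polynomial
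$\chi$ with $\|\chi\|=1$ and $\|\chi\sigma\|\leq C\eps$.

Put $T=fS$. For $h\in A(\bbr)$, it follows from (\ref{e_wind}) and
(\ref{e_per}) that
$$|\langle\chi T,h\rangle|=|\langle S,\chi fh\rangle|\leq
|\langle\chi\sigma,\Per(fh)\rangle|+C\eps\|f\|\|h\|\leq C\eps\|f\|\|h\|.$$
Hence $\|\chi T\|\leq C\eps\|f\|$. On the other hand, if $e_n$ occurs in
$\chi$, then $1-e^{int}=v(nt)$ on a neighbourhood of $E$. Since $T$ is
supported in $E$, this gives $\|(1-e_n)T\|\leq\|T\|/2$. Taking the convex
combination we get $\|T-\chi T\|\leq\|T\|/2$, and so
$\|T\|\leq2\|\chi T\|\leq C\eps\|f\|$. \eop

In the next two lemmas $S=\sum c_ne_n$ belongs to $PF$ and is regarded as a
distribution on $\bbr$. For $m\geq1$ we put
$$F_m=\{x:\sup_N|s_N(S,x)|\leq m\}.$$
This is a closed set, which we view in $\bbt$ or in $\bbr$ as appropriate.

\begin{lemma}\label{l_odd}
If $x\in F_m$, $r>0$ and $g\in A_c$ is supported in $[x-r,x+r]$, then
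$$|\langle S,g+R_xg\rangle|\leq Cmr\|g\|.$$
\end{lemma}

\pf After a translation we may assume that $x=0$. Fix an even function
$\psi\in C_c^\infty(\bbr)$ equal to $1$ on $[-1,1]$. Then
$$(g+R_0g)(t)=2\int\hat g(\xi)\,\psi(t/r)\cos\xi t\,d\xi ,$$
where the integral converges in $A(\bbr)$ and the integrands are supported in
a fixed interval. So it suffices to bound
$|\langle S,\psi(t/r)\cos\xi t\rangle|$ by $Cmr$. Put
$$b(s)=\int\psi(t/r)\cos\xi t\;e^{ist}dt
=\pi r\big(\hat\psi(r(s+\xi))+\hat\psi(r(s-\xi))\big).$$
The function $b$ is even and rapidly decreasing, and its total variation is at
most $Cr$. Summation by parts gives
$$\langle S,\psi(t/r)\cos\xi t\rangle=\sum_nc_nb(n)
=\sum_{N\geq0}s_N(S,0)\big(b(N)-b(N+1)\big),$$
and the bound follows. \eop

We write $|L|$ for the Lebesgue measure of a set $L$.

\begin{lemma}\label{l_key}
Let $f\in A_c$, and suppose that $L=\supp fS$ is a non-empty subset of $F_m$.
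Then
$$\|fS\|\leq Cm\,|L|\,\max_{x\in L}|f(x)| .$$
\end{lemma}

\pf The Fourier transform of a non-zero distribution supported at one point
does not tend to zero. Hence $L$ has no isolated points. Fix $\delta>0$. For
each $x\in L$ choose $y\in L$ with $0<|y-x|<\delta$, and put
$\ell=\ell(x)=|y-x|$. We claim that
\begin{equation}\label{e_piece}
\|wfS\|\leq Cm\ell\,\|wf\|\qquad
\mbox{if }w\in A_c,\ \supp w\subseteq[x-3\ell,x+3\ell].
\end{equation}
To see this, let $z\in F_m\cap[x-3\ell,x+3\ell]$. Lemma \ref{l_odd}, with
$r=13\ell$, gives $|\langle S,g+R_zg\rangle|\leq Cm\ell\|g\|$ for all $g$
supported in $[x-10\ell,x+10\ell]$. Make the affine change of variable which
sends $x$ to $0$ and $y$ to $\pi$, and let $E$ be the image of
$F_m\cap[x-3\ell,x+3\ell]$. Then Lemma \ref{l_local} applies to $wf$ with
$\eps=Cm\ell$, and proves (\ref{e_piece}).

The intervals $(x-\ell(x),x+\ell(x))$ cover $L$. Choose a minimal finite
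subcover $I_j=(x_j-\ell_j,x_j+\ell_j)$, $1\leq j\leq J$, numbered so that
$\ell_1\geq\dots\geq\ell_J$. By minimality no point lies in three of these
intervals. Thus, if $L_\delta$ is the $\delta$-neighbourhood of $L$,
\begin{equation}\label{e_cover}
\sum_j\ell_j\leq|L_\delta| .
\end{equation}
Let $\psi_j$ be the trapezoidal function which equals $1$ on $I_j$ and is
supported in $[x_j-2\ell_j,x_j+2\ell_j]$. Put $\Phi_0=0$ and
$$\Phi_j=\max\{\psi_1,\dots,\psi_j\},\qquad w_j=\Phi_j-\Phi_{j-1}.$$
Then $\sum_jw_j=1$ near $L$. The function $w_j$ takes values in $[0,1]$ and is
supported in $[x_j-2\ell_j,x_j+2\ell_j]$. By the ordering of the intervals,
its Lipschitz constant is at most $2/\ell_j$.

A function $w$ with Lipschitz constant $\Lambda$, supported in an interval of
length $4\ell$, satisfies $\|w\|\leq C\Lambda\ell$. This follows by scaling
from $\|w\|\leq C(\|w\|_2+\|w'\|_2)$. Consequently $\|w_j\|\leq C$ and
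$$\|w_j\,(e^{i\xi t}-e^{i\xi x_j})\|\leq C\min\{1,|\xi|\ell_j\}.$$
Integrating against $\hat f$, we obtain
$$\|w_jf\|\leq C\big(|f(x_j)|+\eta(\delta)\big),\qquad
\eta(\delta)=\int|\hat f(\xi)|\min\{1,|\xi|\delta\}\,d\xi .$$
Now (\ref{e_piece}) and (\ref{e_cover}) give
$$\|fS\|\leq\sum_j\|w_jfS\|\leq
Cm\,|L_\delta|\big(\max_L|f|+\eta(\delta)\big).$$
As $\delta\to0$ we have $|L_\delta|\to|L|$ and $\eta(\delta)\to0$. \eop

\noindent\textit{Proof of Theorem \ref{th_main}. } We prove the second
assertion first. Let $S\neq0$ converge to zero almost everywhere. By Theorem
\ref{th_classical} (i), $S\in PF$. Put $K=\supp S$.

\smallskip

\noindent\textbf{Claim.} If $f\in A(\bbt)$ and $\supp fS\subseteq F_m$, then
$fS=0$.

\smallskip

We first show that $K\setminus F_m$ is dense in $K$. Otherwise there is a
smooth function $\nph$, supported in a short arc, with $\nph S\neq0$ and
$\supp\nph S\subseteq F_m$. Identify the arc with an interval of $\bbr$, and
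let $k_h(t)=h^{-1}\max\{1-|t|/h,0\}$. By Lemma \ref{l_key}, for all $x$ and
all $h>0$,
$$|(k_h*\nph S)(x)|\leq\|k_h(x-\cdot)\nph S\|
\leq Cm\cdot2h\cdot h^{-1}\|\nph\|_\infty .$$
Letting $h\to0$ we see that $\nph S$ is a bounded function. By Theorem
\ref{th_classical} (ii) its Fourier series converges to zero almost
everywhere. Its Fej\'er means converge to it almost everywhere, so $\nph S=0$,
a contradiction.

Now let $f$ be as in the Claim. Near a point where $f$ does not vanish, $f$
has an inverse in $A(\bbt)$, so the supports of $S$ and $fS$ agree there.
Hence $f$ vanishes on $K\setminus F_m$, and by density on all of $K$. Lemma
\ref{l_key}, applied to $\nph f$, now shows that $\nph fS=0$ for every
$\nph\in C_c^\infty(\bbr)$. This proves the Claim.

Let $J_m$ be the ideal of functions in $A(\bbt)$ which vanish near $F_m$. Then
\begin{equation}\label{e_ditkin}
gS\in\overline{J_m\,gS}\qquad\mbox{for every }g\in A(\bbt),
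\end{equation}
where the closure is in the norm of $PF$. Indeed, if $h\in A(\bbt)=PF^*$
annihilates $J_mgS$, then $hgS$ is supported in $F_m$. By the Claim $hgS=0$,
so $h$ annihilates $gS$, and (\ref{e_ditkin}) follows from the Hahn--Banach
theorem.

Given $\eps>0$, put $S_0=S$ and use (\ref{e_ditkin}) to choose successively
$g_m\in J_m$ such that $S_m=g_mS_{m-1}$ satisfies
$\|S_m-S_{m-1}\|<2^{-m}\eps$. The limit $S'$ of this sequence belongs to $PF$,
and $\|S-S'\|<\eps$. The supports of the $S_m$ decrease, and $\supp S_m$ is
disjoint from $F_m$. Hence $\supp S'$ is disjoint from every $F_m$, that is,
$\supp S'\subseteq D$.

Finally, let $E$ be any set of multiplicity, and let $S\neq0$ converge to zero
outside $E$. The set $B$ of points where $S$ fails to converge to zero is a
Borel subset of $E$. If $|B|>0$, then $B$ contains a closed set of positive
measure, whose characteristic function is a non-zero pseudofunction. If
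$|B|=0$, the above construction with $\eps<\|S\|$ gives a non-zero
pseudofunction supported in $D\subseteq B$. In both cases Theorem
\ref{th_classical} (iii) completes the proof. \eop

\noindent\textbf{Remarks (i)} If $K$ is a set of spectral synthesis, the
vanishing of $f$ on $K$ gives $fS=0$ at once. For general $K$ this implication
is not available, because of the failure of synthesis which also underlies
Theorem 3.5 of \cite{t}. The Claim says that a non-zero element $fS$ arising
from such a failure cannot be supported where the partial sums of $S$ are
uniformly bounded.

\smallskip

\noindent\textbf{(ii)} The passage from the Claim to the theorem, by the
Hahn--Banach theorem and iteration, is the argument used to remove closed sets
of uniqueness in \cite{dsr} and \cite{kl}. Here the sets $F_m$ are not assumed
to be sets of uniqueness, and Lemma \ref{l_key} takes the place of that
assumption.

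\section{Unions of Borel sets}\label{s_unions}

By Theorem \ref{th_main}, the union problem becomes a question about
pseudofunctions. If a Borel set contains the support of no non-zero
pseudofunction, can every pseudofunction be moved off it by a small
perturbation? We answer this question in a setting which also covers compact
operators. Let $A$, $\Omega$ and $\ccn$ be as in the Introduction. We denote
by $\ccc(\ccn)$ the norm closed linear span in $A^*$ of the coefficient
functionals
$$f\longmapsto\lambda(fv),\qquad v\in\ccn,\ \lambda\in\ccn^* .$$
It is a submodule of $A^*$.

\begin{definition}\label{d_negl}
A subset $Z\subseteq\Omega$ is \textbf{negligible for} $\ccn$ if it does not
contain the support of a non-zero element of $\ccc(\ccn)$.
\end{definition}

We shall use Martin's theorem on Borel determinacy \cite{m}, in the form given
in Theorem 20.5 of \cite{k}. Suppose that two players alternately choose
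elements of an arbitrary set, subject to rules under which every legal finite
position has a legal continuation. Give the set of moves the discrete topology
and the set of infinite plays the product topology. If the plays won by the
first player form a Borel set, then one of the players has a winning strategy.

The use of games to approximate sets from within goes back to Mycielski and
\'Swierczkowski \cite{ms}, who treated Lebesgue measure. In the game below the
moves are vectors and functionals, and the Hahn--Banach theorem turns a
strategy into an approximation.

\begin{theorem}\label{th_game}
Suppose that the map $f\mapsto fv$ from $A$ to $\ccn$ is weakly compact for
each $v\in\ccn$. Let $Z_1,Z_2,\dots$ be Borel sets which are negligible for
$\ccn$. Then for every $S\in\ccn$ and $\eps>0$ there is
$S'\in\overline{AS}$ such that
$$\|S-S'\|<\eps\quad\mbox{and}\quad
\supp S'\subseteq\supp S\setminus\bigcup_{j=1}^\infty Z_j .$$
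\end{theorem}

\pf It is enough to treat a single negligible Borel set $Z$. Indeed, starting
from $S_0=S$ we can then choose $S_j\in\overline{AS_{j-1}}$ with
$\|S_j-S_{j-1}\|<2^{-j}\eps$ and
$\supp S_j\subseteq\supp S_{j-1}\setminus Z_j$, and pass to the limit. We may
assume that $S\neq0$. Put $\ccm=\overline{AS}$; all elements of $\ccm$ are
supported in $\supp S$.

Two players choose in turn
$$v_0,\ \lambda_0,\ v_1,\ \lambda_1,\ \dots ,$$
Player I choosing $v_n\in\ccm$ and Player II choosing $\lambda_n\in\ccm^*$.
The rules are:

\smallskip

(a) $v_0=S$;

(b) $\lambda_n(v_n)\neq0$ and $\lambda_n(v_{n+1})\neq0$ for $n\geq0$;

(c) for $n\geq1$, the supports of $v_n$ and $\lambda_n$ have diameter at most
$2^{-n}$.

\smallskip

\noindent A legal move always exists: take an element which pairs
non-trivially with the previous move, split it by a partition of unity, and
keep a suitable summand. By (b) the supports of consecutive moves intersect.
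By (c) they therefore converge to a point $z\in\Omega$, which we call the
outcome of the play. Summing the diameters, we see that
\begin{equation}\label{e_outcome}
\supp v_n\cup\supp\lambda_n\subseteq
\{x:{\rm dist}(x,z)\leq4\cdot2^{-n}\},\qquad n\geq1 .
\end{equation}
In particular, the outcome depends continuously on the play. Player I wins if
$z\notin Z$, and Player II wins if $z\in Z$. By Martin's theorem one of them
has a winning strategy, which we fix.

From now on a position means a finite legal sequence of moves which follows
this strategy and ends with a move of the winner. Its level is the index $n$
of that move. There is exactly one position $o$ of level $0$. The successors
of a position are obtained by adding any legal move of the opponent, followed
by the reply prescribed by the strategy. To each position $p$ we shall attach
an element $u_p$ of a fixed Banach module, with two properties:

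\smallskip

(d) $\supp u_p$ is contained in the support of the last move of $p$;

(e) $u_p$ belongs to the norm closed submodule generated by the elements
$u_q$, where $q$ runs over the successors of $p$.

\smallskip

\noindent 1) Suppose that the winner is Player I. Let $u_p\in\ccm$ be the last
move of $p$. If (e) fails, some $\lambda\in\ccm^*$ annihilates the submodule
in question and has $\lambda(u_p)\neq0$. By a partition of unity, a multiple
$f\lambda$ is a legal move after $p$. The reply $u_q$ to this move satisfies
$\lambda(fu_q)\neq0$ by (b), a contradiction.

\smallskip

\noindent 2) Suppose that the winner is Player II, and let $\lambda_p$ be the
last move of $p$. Then $\lambda_p$ lies in the weak* closure of the submodule
generated by the $\lambda_q$, where $q$ runs over the successors of $p$.
Otherwise some $v\in\ccm$ is annihilated by this submodule and has
$\lambda_p(v)\neq0$. A multiple $fv$ is then a legal move, and the reply
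satisfies $\lambda_q(fv)\neq0$, a contradiction.

Let $Q:\ccm^*\to A^*$ be the adjoint of the map $f\mapsto fS$. It is a module
map, and its range lies in $\ccc(\ccn)$ because functionals on $\ccm$ extend
to $\ccn$. As the adjoint of a weakly compact operator, $Q$ is continuous from
the weak* topology to the weak topology. Put $u_p=Q\lambda_p$. Then (d) holds
because $Q$ is a module map, and (e) holds because the weak and norm closures
of a subspace coincide. Moreover $u_o\neq0$, since $u_o(1)=\lambda_o(S)\neq0$.

\smallskip

In either case, let $\delta>0$. Starting with $P_0=\{o\}$ and $U_0=u_o$, we
use (e) to construct finite sets $P_n$ of positions of level $n$ and elements
$$U_n=\sum_{p\in P_n}f_pu_p\quad(f_p\in A),\qquad
\|U_n-U_{n-1}\|<2^{-n}\delta ,$$
such that each member of $P_n$ is a successor of a member of $P_{n-1}$. By
adding terms with zero coefficients, we arrange that each member of $P_{n-1}$
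has a successor in $P_n$. The infinite branches of this finitely branching
tree form a compact set of plays, all following the winning strategy. Their
outcomes form a compact set $L$. By (d) and (\ref{e_outcome}), $U_n$ is
supported within distance $4\cdot2^{-n}$ of $L$ for $n\geq1$. Hence
$U=\lim U_n$ satisfies
$$\supp U\subseteq L,\qquad\|U-u_o\|<\delta .$$
In case 2) we have $L\subseteq Z$, and for $\delta<\|u_o\|$ the element $U$ is
a non-zero member of $\ccc(\ccn)$. This is impossible, as $Z$ is negligible.
So case 1) holds. Then $L\cap Z=\emptyset$, $u_o=S$ and $U\in\ccm$, and we
take $\delta=\eps$ and $S'=U$. \eop

We can now solve the union problem. One of the sets may even be arbitrary.

\begin{theorem}\label{th_union}
Let $E_0,E_1,E_2,\dots\subseteq\bbt$ be sets of uniqueness, and suppose that
$E_j$ is Borel for $j\geq1$. Then $\bigcup_{j=0}^\infty E_j$ is a set of
uniqueness.
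\end{theorem}

\pf Take $A=A(\bbt)$ and $\ccn=PF$. If $S$ is a trigonometric polynomial, the
map $f\mapsto fS$ factors through $L^2(\bbt)$ and is thus weakly compact. By
approximation in norm, the same holds for every $S\in PF$. The coefficient
functionals are the elements $hS$ with $h\in A(\bbt)$ and $S\in PF$, so
$\ccc(PF)=PF$. By Theorem \ref{th_classical} (iii), every set of uniqueness is
negligible for $PF$.

Suppose that the union is a set of multiplicity. By Theorem \ref{th_main} it
contains the support of a non-zero pseudofunction $S$. Theorem \ref{th_game},
with $\eps<\|S\|$, gives a non-zero pseudofunction $S'$ with
$$\supp S'\subseteq\supp S\setminus\bigcup_{j=1}^\infty E_j\subseteq E_0 .$$
This contradicts the negligibility of $E_0$. \eop

\noindent\textbf{Remark} As is well known, two arbitrary sets cannot be
allowed. The circle is the union of a Bernstein set and its complement. All
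closed subsets of either set are countable, so they support no non-zero
pseudofunctions. By Theorem \ref{th_main} both sets are sets of uniqueness.

\bigskip

We turn to masa-bimodules, for which we have to identify the negligible sets.
We use Grothendieck's theorem in the following form (see \cite{p}). For every
$\gamma\in V^*$ there are probability measures $\mu'$ on $X$ and $\nu'$ on $Y$
such that
$$|\gamma(a\otimes b)|\leq K_G\|\gamma\|\,\|a\|_{L^2(\mu')}\|b\|_{L^2(\nu')}
\qquad(a\in C(X),\ b\in C(Y)),$$
where $K_G$ is an absolute constant.

\begin{proposition}\label{p_groth}
Every operator set of uniqueness is negligible for the $V$-module $\cck$.
\end{proposition}

\pf Let $0\neq\gamma\in\ccc(\cck)$. We must find a non-zero compact operator
supported in $\supp\gamma$. Call a functional on $V$ elementary if it is a
finite sum of functionals of the form
$$a\otimes b\longmapsto\int au\,d\mu\int bv\,d\nu,\qquad
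u\in L^1(\mu),\ v\in L^1(\nu).$$
A coefficient functional of $\cck$ has the form
$w\mapsto{\rm tr}(H(w\cdot T))$, with $T$ compact and $H$ of trace class.
Approximating $T$ and $H$ by finite rank operators, we see that it is a norm
limit of elementary functionals. Hence $\gamma=\sum_{k\geq1}\gamma_k$, where
the $\gamma_k$ are elementary and $\|\gamma_k\|\leq M4^{-k}$ for some $M$.

Let $\mu_k,\nu_k$ be the measures given by Grothendieck's theorem for
$\gamma_k$, and let $p_k\mu$ and $q_k\nu$ be their absolutely continuous
parts. The inequality remains valid for these parts. To see this, choose a
Borel set which carries $\mu$ and is null for the singular part of $\mu_k$.
Take continuous functions $0\leq h_j\leq1$ which converge to its
characteristic function $(\mu+\mu_k)$-almost everywhere. Replace $a$ by $ah_j$
and use dominated convergence, then argue in the same way for $b$.

Put
$$p=\Big(1+\sum_k2^{-k}p_k\Big)^{1/2}\in L^2(\mu),\qquad
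q=\Big(1+\sum_k2^{-k}q_k\Big)^{1/2}\in L^2(\nu).$$
Then
$$|\gamma_k(a\otimes b)|\leq K_GM2^{-k}\|ap\|_{L^2(\mu)}\|bq\|_{L^2(\nu)} .$$
The functions $ap$ and $bq$ are dense in the respective Hilbert spaces. So
there are operators $T_k$ with $\|T_k\|\leq K_GM2^{-k}$ and
$$\int T_k(ap)\,bq\,d\nu=\gamma_k(a\otimes b).$$
They have finite rank because the $\gamma_k$ are elementary. Thus $T=\sum T_k$
is compact and represents $\gamma$ in the same way; in particular $T\neq0$.

Let $\alpha\times\beta$ be an open rectangle disjoint from $\supp\gamma$. Then
$\gamma(a\otimes b)=0$ for $a\in C_c(\alpha)$ and $b\in C_c(\beta)$. The
corresponding functions $ap$ and $bq$ are dense in the ranges of $P(\alpha)$
and $P(\beta)$. Hence $P(\beta)TP(\alpha)=0$, and
$\supp T\subseteq\supp\gamma$. \eop

\begin{theorem}\label{th_op}
Let $\kappa_1,\kappa_2,\dots\subseteq X\times Y$ be Borel operator sets of
uniqueness, and let $\kappa$ be their union. If $\ccu$ is a norm closed
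masa-bimodule, then every compact operator $T\in\ccu$ is a norm limit of
compact operators in $\ccu$ whose supports are contained in
$\supp T\setminus\kappa$. In particular, $\kappa$ is an operator set of
uniqueness.
\end{theorem}

\pf If $T$ has finite rank, then the integral kernel of $w\cdot T$ is the
product of $w$ and the kernel of $T$. So the map $w\mapsto w\cdot T$ factors
through the Hilbert--Schmidt operators and is weakly compact. By approximation
in norm, it is weakly compact for every $T\in\cck$. If $T\in\ccu\cap\cck$,
then $\overline{V\cdot T}\subseteq\ccu\cap\cck$. The first assertion now
follows from Proposition \ref{p_groth} and Theorem \ref{th_game}. For the
second take $\ccu=\cck$. If $\supp T\subseteq\kappa$, the approximating
operators have empty support, so $T=0$. \eop

Finally, let $X=Y=\bbt$ with Lebesgue measure, and for $E\subseteq\bbt$ put
$$E^*=\{(x,y):y-x\in E\}.$$
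A closed set $E$ is a set of uniqueness if and only if $E^*$ is an operator
set of uniqueness \cite{f}, \cite{stt}. Our main result removes every
condition on the set.

\begin{corollary}\label{c_transfer}
An arbitrary subset $E\subseteq\bbt$ is a set of uniqueness if and only if
$E^*$ is an operator set of uniqueness.
\end{corollary}

\pf If $E$ is a set of multiplicity, it contains a closed set of multiplicity
$L$ by Theorem \ref{th_main}. Then $L^*\subseteq E^*$ supports a non-zero
compact operator. Conversely, let $T\neq0$ be compact with
$\supp T\subseteq E^*$. The set $L=\{y-x:(x,y)\in\supp T\}$ is a compact
subset of $E$, and $\supp T\subseteq L^*$. Hence $L$, and therefore $E$, is a
set of multiplicity. \eop

2020 Mathematics Subject Classification: Primary 42A63; Secondary 43A45,
43A46, 47L05, 03E15.

\end{document}
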